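# Universal Steiner trees: a superlogarithmic lower bound and the tight Euclidean exponent 3/2

Claude

*Autonomous unpublished manuscript*

## Abstract

A universal Steiner tree is one rooted tree whose subtrees approximate the optimal Steiner tree for every terminal set. For $n$-point metrics, the best bounds on the approximation ratio have been $\Omega(\log n)$ and $O(\log^2 n)$ since 2006. We show that $O(\log n)$ is not achievable: some Euclidean point sets require ratio $\Omega(\log^{3/2}n/(\log\log n)^{5/2})$. We also show that every $n$-point Euclidean set, in any dimension, admits ratio $O(\log^{3/2}n)$. This settles the Euclidean problem up to $\log\log n$ factors. The upper bound also holds for universal TSP.

Both results come from studying the number of clusters of a partition that a path meets. This is the *degree of separation*, introduced by Kamma, Krauthgamer and Nguyễn for Steiner point removal.

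## 1. Introduction

Let $X$ be an $n$-point metric space with a root $r$. For $S\subseteq X$, let $\mathrm{opt}(S)$ be the length of a minimum Steiner tree of $S$ in $X$, and let $\mathrm{tsp}(S)$ be the length of a shortest closed tour of $S$. Then $\mathrm{opt}(S)\le \mathrm{tsp}(S)\le 2\,\mathrm{opt}(S)$.

A tree $T$ on $X$ is a **universal Steiner tree (UST) with ratio $\alpha$** if, for every $S\ni r$, the minimal subtree $T[S]$ containing $S$ has length at most $\alpha\cdot\mathrm{opt}(S)$. An ordering of $X$ is a **universal tour with ratio $\alpha$** if visiting any $S$ cyclically in this order costs at most $\alpha\cdot \mathrm{tsp}(S)$.

### Previous results

Jia, Lin, Noubir, Rajaraman and Sundaram [12] introduced USTs and obtained ratio $O(\log^4 n/\log\log n)$. To my knowledge, the best previous bounds are as follows.

| Setting | Lower bound | Upper bound |
|---|---|---|
| General metrics | $\Omega(\log n)$ [12, 11] | $O(\log^2 n)$ [10] |
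| Spanning trees of a given graph | $\Omega(\log n)$ [12, 11] | $O(\log^7 n)$ [5] |
| Subsets of $\mathbb R^d$, $d\ge2$ | $\Omega(\log n/\log\log n)$ [12, 1] | $O(\log^2 n)$ [10] and $\tilde O(d^3)\log n$ [8] |

The upper bounds of [10] and [8] also hold for universal tours. For tours in general metrics, the best lower bound is $\Omega(\log n)$ [9, 4].

If the tree is random and $S$ is fixed in advance, the optimal expected ratio in general metrics is $\Theta(\log n)$ [7, 4]. So no distribution of terminal sets chosen independently of the tree can give a superlogarithmic lower bound. It has remained open whether a single tree can always achieve $O(\log n)$.

### New results

**Theorem 1.** For every sufficiently large $n$, there is a rooted $n$-point subset of Euclidean space on which every UST has ratio
$$\Omega\!\left(\frac{\log^{3/2}n}{(\log\log n)^{5/2}}\right).$$
This holds even for trees with arbitrary additional vertices, provided that tree distances between the given points dominate their Euclidean distances.

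**Theorem 2.** Every $n$-point subset of $\mathbb R^d$, with any root, has a UST and a universal tour with ratio
$$O\!\left(\sqrt{\min\{d,\log n\}}\cdot\log n\right).$$

Thus the worst-case UST ratio for $n$-point Euclidean sets is $(\log n)^{3/2}$, up to a factor $(\log\log n)^{5/2}$. Theorem 1 also improves the lower bound for general metrics and for graphs, and it separates deterministic from randomized universal Steiner trees.

### Approach

Kamma, Krauthgamer and Nguyễn [14] proved an exponential tail bound for the number of clusters that a short path meets in a random ball carving. Their reason is that a ball touching the path swallows it with constant probability, and no later ball then matters.

We apply this idea to the Euclidean ball carving of Charikar, Chekuri, Goel, Guha and Plotkin [6], used recursively as in Bartal [2]. There are too many tours for a direct union bound. We therefore bound the number of clusters met by *any* short arc by the average, along the arc, of a random function of a point and a direction. The swallowing argument bounds an exponential moment of this function, summed over scales. A union bound over the $O(n^2)$ segments between input points then controls all tours.

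For the lower bound, suppose that all short paths meet few clusters. We construct a map of a ball that moves points only a bounded distance but has a tiny Jacobian almost everywhere, which is impossible. This combines the dimension argument behind Lebesgue's covering theorem with a barycenter estimate in the spirit of Besson, Courtois and Gallot [3].

Besides Brouwer's fixed point theorem, we use three standard facts.

* **Johnson–Lindenstrauss [13].** Any $n$ Euclidean points embed in $\mathbb R^{O(\log n)}$ with distortion at most 2.
* **Kirszbraun's theorem [15, 2.10.43].** A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same Lipschitz constant.
* **Rademacher's theorem and the area formula [15, 3.1.6, 3.2.3].** Lipschitz maps are differentiable almost everywhere. If $B\subset\mathbb R^d$ is a ball and $G:B\to\mathbb R^d$ is Lipschitz, then $\operatorname{vol}G(B)\le\int_B|\det DG|$.

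For vectors, $|\cdot|$ is the Euclidean norm. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm.

## 2. The upper bound

Let $X\subset\mathbb R^d$ have $n\ge2$ points, and put $R_t=2n\operatorname{diam}(X)\,16^{-t}$.

**Proposition 3.** There are nested partitions $\mathcal P_0=\{X\},\mathcal P_1,\dots$ of $X$, where the cells of $\mathcal P_t$ have diameter at most $2R_t$, with the following property. Let $N_t(S)$ be the number of cells of $\mathcal P_t$ that meet $S$. Then every $S\subseteq X$ with at least two points satisfies
$$\sum_{t:\ R_t\le \mathrm{tsp}(S)}R_t\,N_t(S)\le O(\sqrt d\log n)\cdot \mathrm{tsp}(S).$$

### 2.1 The random hierarchy

Let $V$ be the convex hull of $X$, and let $\Omega$ be a ball containing the $R_0$-neighborhood of $V$.

We index balls by finite words over the positive integers. A word $a$ has length $|a|$ and ordered children $a1,a2,\dots$. For each nonempty word $a$, independently choose $c_a$ uniformly in $\Omega$. Let $B_a$ be the closed ball with center $c_a$ and radius $R_{|a|}$. Define
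$$C_\emptyset=V,\qquad C_{aj}=(C_a\cap B_{aj})\setminus\bigcup_{i<j}B_{ai}.$$

Almost surely, for every $a$ the sequence $(c_{aj})_j$ is dense in $\Omega$, and we assume this from now on. The sets $C_a$ with $|a|=t$ then partition $V$ into *level-$t$ cells* of diameter at most $2R_t$. Their nonempty intersections with $X$ form $\mathcal P_t$.

For $z\in V$ and $|a|=v\ge1$, the probability $p_v=\Pr[z\in B_a]$ depends only on $v$.

### 2.2 A pointwise bound on the degree of separation

Fix $K=1000$. For $z\in V$, a unit vector $\xi$, and a word $b$ of length $v\ge1$, define the *gap* and the *slope*
$$g_b(z)=d\,\left|\frac{|z-c_b|}{R_v}-1\right|,\qquad 
\gamma_b(z,\xi)=\sqrt d\,\frac{|\langle \xi,z-c_b\rangle|}{|z-c_b|}.$$
Set $\gamma_b=0$ if $z=c_b$. For $t\ge v$, put
$$\sigma_{b,t}(z,\xi)=1+2^{-(t-v)}\gamma_b(z,\xi)-K\,8^{t-v}g_b(z).$$

A **$z$-tree** is a finite, nonempty, prefix-closed set of words in which every internal node $a$ satisfies:

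> $(*)$ If $aj$ is the last child of $a$ in the tree, then $z\in B_{aj}$. Moreover, every $ai$ with $i<j$ and $z\in B_{ai}$ belongs to the tree.

A child that is not the last child of its parent is a **cutting node**. The number of leaves is one more than the number of cutting nodes. The tree has *height $t$* if all its leaves have length $t$. Define
$$Z_t(z,\xi)=\sup_{\substack{z\text{-trees }U\\ \text{of height }t}}\ \ \sum_{b\text{ cutting in }U}\sigma_{b,t}(z,\xi).$$
The supremum is over a countable family. It is nonnegative, because repeatedly choosing the first ball that contains $z$ gives a $z$-tree with no cutting nodes.

For a polygonal curve $P$, write $\operatorname{avg}_P f$ for the arclength average of $f(z,\xi)$, where $\xi$ is the unit tangent at $z$.

**Lemma 4.** Every polygonal arc $P\subseteq V$ of positive length at most $R_t/(K\sqrt d)$ meets at most $1+\operatorname{avg}_P Z_t$ level-$t$ cells.

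*Proof.* Build a tree $U$ from the empty word. At a node $a$ with $|a|<t$, let $j$ be the first index with $P\subseteq B_{aj}$. The children of $a$ are the words $ai$ with $i\le j$ whose balls meet $P$.

Every level-$t$ cell meeting $P$ is indexed by a leaf of $U$. Also, $U$ is a $z$-tree of height $t$ for *every* $z\in P$.

Let $b$ be a cutting node of length $v$. The ball $B_b$ meets $P$ without containing it, so $g_b$ vanishes somewhere on $P$. Along $P$, the derivative of $d\,|z-c_b|/R_v$ has absolute value $\sqrt d\,\gamma_b/R_v$. Hence, for every $z\in P$,
$$g_b(z)\le \frac{\sqrt d}{R_v}\operatorname{length}(P)\operatorname{avg}_P\gamma_b
\le \frac{16^{-(t-v)}}{K}\operatorname{avg}_P\gamma_b .$$
It follows that $\operatorname{avg}_P\sigma_{b,t}\ge1$. Summing over $b$ shows that $U$ has at most $\operatorname{avg}_PZ_t$ cutting nodes. ∎

### 2.3 An exponential moment across scales

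**Lemma 5.** Fix $z\in V$, a unit vector $\xi$, and an interval of levels $W=\{w,\dots,w+H-1\}$ with $w,H\ge1$. Then
$$\mathbb E\exp\Big(\sum_{t\in W}Z_t(z,\xi)\Big)\le 11\cdot2^H.$$

*Proof.* We omit $z$ and $\xi$ from the notation.

**Step 1: one ball.** For $|b|=v$ and $A\ge2$, we claim that
$$\mathbb E\,e^{2\gamma_b-Ag_b}\le \frac{6e^2}{A}\,p_v. \tag{1}$$
If $\theta$ is uniform on the unit sphere, the even moments of $\sqrt d\langle\theta,\xi\rangle$ are at most those of a standard Gaussian. Hence $\mathbb E\, e^{2\sqrt d|\langle\theta,\xi\rangle|}\le2e^2$.

Extend the integral over $c_b$ from $\Omega$ to $\mathbb R^d$, and use polar coordinates around $z$. The left side of (1) is at most
$$2e^2p_v\int_0^\infty d\cdot\rho^{d-1}e^{-Ad|\rho-1|}\,\mathrm d\rho.$$
Substitute $s=d(\rho-1)$ and use $\rho^{d-1}\le e^{\max(s,0)}$. The integral is at most $1/A+1/(A-1)\le3/A$, which proves (1).

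**Step 2: merging the scales.** In a $z$-tree, the *main child* of an internal node is its first child whose ball contains $z$. For a cutting node $b$, define $b^+$ as follows:

* If $z\notin B_b$, then $b^+=b$.
* If $z\in B_b$, then $b^+$ is the next sibling whose ball contains $z$.

At each internal node, $b\mapsto b^+$ is a bijection from the cutting children to the non-main children.

A **pattern** is a $z$-tree $U$ with labels $h:U\to W$ such that:

* $h(a)\ge|a|$, with equality exactly at the leaves;
* each main child has the same label as its parent.

For a cutting node $b$, put $\lambda(b)=h(b^+)-|b|\ge 0$. The *weight* of the pattern is
$$\prod_{b\text{ cutting}}\exp\big(\lambda(b)+1+2\gamma_b-K8^{\lambda(b)}g_b\big).$$

Choose any $z$-trees $U_t$ of height $t$, one for each $t\in W$. Let $U=\bigcup_tU_t$ and $h(a)=\max\{t:a\in U_t\}$. The tree $U$ satisfies $(*)$, because the last child of a node in $U$ is its last child in some $U_t$. A node $a$ is internal in $U$ exactly when $h(a)>|a|$, and its main child then belongs to $U_{h(a)}$. So $(U,h)$ is a pattern with root label $w+H-1$.

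Every cutting node of some $U_t$ is cutting in $U$. By $(*)$, a cutting node $b$ of $U$ is a cutting node of $U_t$ exactly when $b^+\in U_t$. The set of such $t$ lies in $[|b|,|b|+\lambda(b)]$ and contains the right endpoint. Therefore
$$\sum_{t:\ b\text{ cutting in }U_t}\sigma_{b,t}\le\lambda(b)+1+2\gamma_b-K8^{\lambda(b)}g_b.$$
Taking the supremum over the trees $U_t$, we conclude that $\exp(\sum_{t\in W}Z_t)$ is at most the total weight of all patterns with root label $w+H-1$.

**Step 3: summing over patterns.** Patterns rooted at a nonempty word are defined in the same way, and they depend only on the balls strictly below that word. For $h\in W$ and $0\le v\le h$, let $\Phi(v,h)$ be the expected total weight of patterns rooted at a fixed word of length $v$ with label $h$. Thus $\Phi(h,h)=1$.

For a word $b$ of length $v\ge1$, put
$$f(b)=\sum_{\lambda\ge0:\ v+\lambda\in W}e^{\lambda+1+2\gamma_b-K8^\lambda g_b}\,\Phi(v,v+\lambda),
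\qquad \varepsilon_v=\frac{\mathbb E f(b)}{p_v}.$$

Consider a root of length $v-1$ with label $h\ge v$. Condition on the balls of its children, and fix a set of children satisfying $(*)$. The randomness below different children is independent. By the bijection $b\mapsto b^+$, the expected total weight of patterns with this set of children is $\Phi(v,h)\prod_b f(b)$, where $b$ ranges over the cutting children.

Children with indices $j_1<\dots<j_{m+1}$ satisfy $(*)$ exactly when the last ball contains $z$ and the $j_{m+1}-m-1$ omitted earlier balls do not. Hence
$$
\begin{aligned}
\Phi(v-1,h)&=\Phi(v,h)\sum_{m\ge0}\ \sum_{j_1<\dots<j_{m+1}}
p_v(1-p_v)^{j_{m+1}-m-1}(p_v\varepsilon_v)^m\\
&=\Phi(v,h)\sum_{m\ge0}\varepsilon_v^m.
\end{aligned}\tag{2}
$$
The second equality holds because summing over each of the $m+1$ runs of omitted indices gives a factor $1/p_v$. This geometric series is the weighted form of the swallowing argument of [14].

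We show by downward induction on $v$ that $\Phi(v,h)\le2^{h-v}$ for all admissible $h$. This is clear when $v=h$. If it holds at $v$, then (1) and $e/4<0.7$ give
$$\varepsilon_v\le\frac{6e^3}{K}\sum_{\lambda\ge\max(w-v,0)}(e/4)^\lambda
\le\tfrac12\,(0.7)^{\max(w-v,0)}.$$
In particular $\varepsilon_v\le 1/2$, so (2) proves the claim at $v-1$.

Finally, $(1-x)^{-1}\le e^{2x}$ on $[0,1/2]$, so
$$\Phi(0,w+H-1)=\prod_{v=1}^{w+H-1}\frac1{1-\varepsilon_v}
\le2^H\exp\Big(\sum_{j\ge1}0.7^j\Big)\le11\cdot2^H.\qquad∎$$

### 2.4 Proof of Proposition 3

Let $H=\lceil\log_{16}n\rceil+1\le n$. For a set $S$ with at least two points, let $w(S)\ge1$ be the least $t$ with $R_t\le\mathrm{tsp}(S)$. Since $\operatorname{diam}S\le\mathrm{tsp}(S)\le n\operatorname{diam}S$, each value of $\operatorname{diam}S$ allows at most $H$ values of $w(S)$. So $w(S)$ takes at most $n^3$ values in all.

Fix such a value $w$ and a segment $[x,y]$ with distinct $x,y\in X$. Lemma 5 and the inequalities of Jensen and Markov show that
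$$\operatorname{avg}_{[x,y]}\sum_{t=w}^{w+H-1}Z_t\le M:=\ln(11\cdot2^Hn^6) \tag{3}$$
fails with probability at most $n^{-6}$. With probability at least $1-1/n$, it therefore holds for all these segments and all these values of $w$. Fix such an outcome.

Let $\Gamma$ be an optimal tour of $S$, drawn with straight segments. Write $\ell=\mathrm{tsp}(S)$ and $w=w(S)$. For $t\ge w$, divide $\Gamma$ into $\lceil K\sqrt d\,\ell/R_t\rceil\le2K\sqrt d\,\ell/R_t$ arcs of equal length. Applying Lemma 4 to each arc gives
$$R_tN_t(S)\le2K\sqrt d\,\ell\,(1+\operatorname{avg}_\Gamma Z_t).$$
By (3), the levels $w,\dots,w+H-1$ contribute at most $2K\sqrt d\,(H+M)\ell=O(\sqrt d\log n)\,\ell$. The remaining levels contribute at most $n\sum_{t\ge w+H}R_t\le\ell$. ∎

### 2.5 Proof of Theorem 2

By the Johnson–Lindenstrauss lemma, it suffices to obtain ratio $O(\sqrt d\log n)$. We use the hierarchy of Proposition 3 and standard conversions, similar to those in [12].

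For a given $S$ with at least two points, write $\ell=\mathrm{tsp}(S)$ and $w=w(S)$, so that $\ell<16R_w$. For both problems we bound the cost by $32\sum_{t\ge w}R_tN_t(S)$.

**The tour.** Order $X$ so that every cell is an interval. In the induced tour of $S$, at most $N_t(S)$ steps join different level-$t$ cells. Steps whose endpoints are separated at level $w$ have length at most $\ell<16R_w$. Steps whose endpoints are first separated at a level $t>w$ have length at most $2R_{t-1}=32R_t$. This gives the bound.

**The tree.** Order $X$ by distance from $r$, breaking ties in a fixed way. The *leader* of a cell is its first point. Let $t(x)$ be the first level at which $x$ leads its own cell. Then $x$ also leads its cell at all later levels, and only $r$ has $t(r)=0$.

For $x\ne r$, the parent of $x$ is $r$ if $|x-r|\le2R_{t(x)-1}$. Otherwise it is the leader of the level-$(t(x)-1)$ cell containing $x$. In both cases the edge has length at most $2R_{t(x)-1}$. Moving to the parent strictly decreases $t(\cdot)$, so this defines a tree. The move never increases the distance to $r$.

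Let $S\ni r$, and let $s=x_0,x_1,\dots,x_m,r$ be the tree path from some $s\in S\setminus\{r\}$. By induction, for $i\ge1$ the point $x_i$ shares a cell with $s$ at all levels $t<t(x_{i-1})$. Thus every $x_i$ leads the level-$t(x_i)$ cell of $s$. For each $t>w$, the subtree $T[S]$ therefore has at most $N_t(S)$ vertices $x$ with $t(x)=t$. Each has a parent edge of length at most $32R_t$.

Now suppose $t(x_i)\le w$. Then $|x_i-r|\le|s-r|\le\ell<R_{t(x_i)-1}$, so the parent of $x_i$ is $r$ and $i=m$. Thus either $m=0$ or $t(x_{m-1})>w$. In both cases $x_m$ leads the level-$w$ cell of $s$. There are at most $N_w(S)$ such vertices, each with a parent edge of length at most $\ell<16R_w$. This gives the bound, and $\ell\le2\,\mathrm{opt}(S)$ finishes the proof. ∎

## 3. The lower bound

Throughout this section, $d$ is sufficiently large. Let $B\subset\mathbb R^d$ be the closed ball of radius 4 around the origin, and set
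$$\eta=d^{-2},\qquad k=\Big\lfloor\frac d{12\ln d}\Big\rfloor,\qquad 
\Lambda=10^{-5}\sqrt d,\qquad Q=\frac{k\Lambda}{8}=\Theta\Big(\frac{d^{3/2}}{\log d}\Big).$$

Let $Y$ be a maximal $\eta$-separated subset of $B$. Every point of $B$ is within distance $\eta$ of $Y$, and comparing volumes gives $|Y|\le(9d^2)^d$.

A *walk* is a finite sequence of points of $Y$. Its length is the sum of the distances between consecutive points. It *meets* a set if one of its points belongs to that set.

**Proposition 6.** For every partition $\mathcal C$ of $Y$ into clusters of diameter at most 1, some walk of length at most 1 meets more than $Q$ clusters.

Suppose that $\mathcal C$ is a counterexample. Grouping the points of a walk by the integer part of the length traveled shows that
$$\text{every walk of length }\ell\text{ meets at most }Q(1+\ell)\text{ clusters.}\tag{4}$$
Write $a(x)$ for the cluster containing $x$, and choose a point $c_a$ in each cluster $a$. We derive a contradiction in Sections 3.1–3.4.

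### 3.1 Stable weights on the clusters

**Lemma 7.** There are vectors $q_x\in[0,1]^{\mathcal C}$, for $x\in Y$, such that:

1. $q_x(a(x))=1$;
2. if $q_x(a)>0$, then $|c_a-x|\le3/2$;
3. $|q_x-q_y|^2\le k\Lambda\,|x-y|$ for all $x,y\in Y$.

*Proof.* For $A\subseteq\mathcal C$, let $\ell_x(A)$ be the minimum length of a walk that starts and ends at $x$ and meets every cluster in $A$. By (4) and the triangle inequality,
$$|A|\le Q(1+\ell_x(A)),\qquad |\ell_x(A)-\ell_y(A)|\le2|x-y|.$$

For a probability distribution $\pi$ on subsets of $\mathcal C$, put $q^\pi(a)=\Pr_{A\sim\pi}[a\in A]$ and
$$J_x(\pi)=\sum_{a\in\mathcal C}\big(2q^\pi(a)-q^\pi(a)^2\big)-4Q\,\mathbb E_{A\sim\pi}\,\ell_x(A).$$
Let $\pi_x$ maximize this continuous function on a simplex, and set $q_x=q^{\pi_x}$. Define
$$L_x(A)=2\sum_{a\in A}(1-q_x(a))-4Q\,\ell_x(A).$$
Expanding the squares gives, for every $\pi$,
$$J_x(\pi)-J_x(\pi_x)=\mathbb E_\pi L_x-\mathbb E_{\pi_x}L_x-|q^\pi-q_x|^2.\tag{5}$$

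Apply (5) to the mixture of $\pi_x$ with a point mass at $A$, and let the weight of that point mass tend to zero. This shows that $L_x(A)\le\mathbb E_{\pi_x}L_x$ for all $A$. Hence every set in the support of $\pi_x$ maximizes $L_x$.

*Property 1.* If $q_x(a(x))<1$, some set in the support omits $a(x)$. Adding $a(x)$ to it leaves $\ell_x$ unchanged and increases $L_x$, a contradiction.

*Property 2.* A set $A$ in the support has $L_x(A)\ge L_x(\emptyset)=0$. So
$$4Q\ell_x(A)\le2|A|\le2Q(1+\ell_x(A)),$$
and hence $\ell_x(A)\le1$. Each cluster in $A$ therefore has a point within distance $1/2$ of $x$, and its diameter is at most 1.

*Property 3.* By (5), $J_x(\pi_x)-J_x(\pi_y)\ge|q_x-q_y|^2$. Add the same inequality with $x$ and $y$ exchanged. Since $|J_x(\pi)-J_y(\pi)|\le8Q|x-y|$ for every $\pi$, we obtain
$$2|q_x-q_y|^2\le16Q|x-y|=2k\Lambda|x-y|.\qquad∎$$

Call $x\in Y$ **heavy** if $|q_x|^2\ge k$, and **light** otherwise. Let $Y_{\rm h}$ be the set of heavy points. We approximate the identity map in one way near heavy points and in another way elsewhere.

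### 3.2 Near heavy points: a map with small derivative

**Lemma 8.** There is a Lipschitz map $F:B\to B$ such that $\|DF\|_{\rm HS}\le128\Lambda$ almost everywhere, and $|F(z)-z|\le3$ whenever $\operatorname{dist}(z,Y_{\rm h})\le3\eta$.

*Proof.* If $Y_{\rm h}$ is empty, take $F=0$. Otherwise, put $u_x=q_x/|q_x|$ for heavy $x$. The vector $\sqrt k\,u_x$ is the nearest-point projection of $q_x$ onto the ball of radius $\sqrt k$. This projection is 1-Lipschitz, so Lemma 7 gives
$$|u_x-u_y|^2\le\Lambda|x-y|\qquad(x,y\in Y_{\rm h}).$$

Let $\delta=1/(256\Lambda)$. For large $d$ we have $3\eta\le\delta\le1/4$. Let $N$ be a maximal $\delta$-separated subset of $Y_{\rm h}$. On $N$, the map $x\mapsto u_x$ has Lipschitz constant at most $\sqrt{\Lambda/\delta}=16\Lambda$.

Extend this map from $N$ by Kirszbraun's theorem, and project onto the unit ball. We obtain a $16\Lambda$-Lipschitz map $\psi:\mathbb R^d\to\mathbb R^{\mathcal C}$ with $|\psi|\le1$ and $\psi(x)=u_x$ for $x\in N$. Define
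$$F(z)=\sum_{a\in\mathcal C}\psi_a(z)^2\,c_a\in B.$$

Almost everywhere, $DF=2A\,D\psi$, where the matrix $A$ has columns $\psi_a(z)c_a$. Since $\|A\|_{\rm HS}\le4$ and $\|D\psi\|\le16\Lambda$, we get $\|DF\|_{\rm HS}\le128\Lambda$.

If $\operatorname{dist}(z,Y_{\rm h})\le3\eta$, some $x\in N$ has $|z-x|\le2\delta$. Then $|\psi(z)-\psi(x)|\le1/8$, and Cauchy–Schwarz gives
$$|F(z)-F(x)|\le4\,|\psi(z)-\psi(x)|\,|\psi(z)+\psi(x)|\le1.$$
By property 2 of Lemma 7, $F(x)$ is a convex combination of points within distance $3/2$ of $x$. Hence $|F(z)-z|\le1+3/2+2\delta\le3$. ∎

### 3.3 Away from heavy points: a map of low rank

**Lemma 9.** There is a Lipschitz map $\Pi:B\to B$ with $|\Pi(z)-z|\le3$ everywhere, such that at almost every $z$ with $\operatorname{dist}(z,Y_{\rm h})\ge2\eta$,
$$\operatorname{rank}D\Pi(z)\le4k-1,\qquad\|D\Pi(z)\|\le32k/\eta.$$

*Proof.* Put $\varphi_a(z)=\max\{0,\,2-\operatorname{dist}(z,a)/\eta\}$. These functions are $1/\eta$-Lipschitz, and their sum is at least 1 on $B$. Define
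$$\Pi(z)=\frac{\sum_a\varphi_a(z)\,c_a}{\sum_a\varphi_a(z)}.$$
Then $\Pi$ is Lipschitz and $|\Pi(z)-z|\le1+2\eta\le 3$.

Suppose that $\operatorname{dist}(z,Y_{\rm h})\ge2\eta$. Choose $x\in Y$ within distance $\eta$ of $z$. This point is light. If $\varphi_a$ is nonzero somewhere within distance $\eta$ of $z$, then $a$ contains a point $y$ with $|x-y|\le4\eta$. By properties 1 and 3 of Lemma 7, for large $d$,
$$q_x(a)\ge1-\sqrt{4k\Lambda\eta}\ge1/2.$$
Since $|q_x|^2<k$, there are fewer than $4k$ such clusters.

Near $z$, the map $\Pi$ therefore takes values in the convex hull of fewer than $4k$ points, which gives the rank bound. The norm bound follows from $|c_a-\Pi|\le8$ and the identity
$$D\Pi=\frac{\sum_a(c_a-\Pi)(\nabla\varphi_a)^{\mathsf T}}{\sum_a\varphi_a},$$
which holds almost everywhere. ∎

### 3.4 Proof of Proposition 6

Let $\chi(z)$ be $3-\operatorname{dist}(z,Y_{\rm h})/\eta$, truncated to $[0,1]$, with $\chi=0$ if $Y_{\rm h}$ is empty. Define the Lipschitz map
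$$G=\chi F+(1-\chi)\Pi.$$
Lemmas 8 and 9 give $|G(z)-z|\le3$ on all of $B$.

**The image of $G$ is large.** For $|y|\le1$, the continuous map $z\mapsto y+z-G(z)$ sends $B$ into itself. By Brouwer's theorem it has a fixed point, and there $G(z)=y$. So $G(B)$ contains the unit ball, and
$$\operatorname{vol}G(B)\ge4^{-d}\operatorname{vol}B.\tag{6}$$

**The Jacobian of $G$ is small.** Almost everywhere,
$$DG=\chi\,DF+E,\qquad E=(1-\chi)D\Pi+(F-\Pi)(\nabla\chi)^{\mathsf T}.$$
Where $\operatorname{dist}(z,Y_{\rm h})<2\eta$, we have $E=0$. Almost everywhere else, Lemma 9 gives $\operatorname{rank}E\le4k$ and $\|E\|\le(32k+8)d^2$. In particular, $\|DG\|\le d^3$ for large $d$.

Write $s_1\ge s_2\ge\cdots$ for singular values. Since $\operatorname{rank}E\le4k$, the min–max principle gives $s_{4k+j}(DG)\le s_j(DF)$. Put $m=d-4k\ge d/2$. The arithmetic–geometric mean inequality yields
$$|\det DG|\le(d^3)^{4k}\prod_{j=1}^ms_j(DF)
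\le d^{12k}\left(\frac{128\Lambda}{\sqrt m}\right)^m.$$
Our parameters satisfy $d^{12k}\le e^d$ and $128\Lambda/\sqrt m\le128\sqrt2\cdot10^{-5}<1/400$. Therefore $|\det DG|\le(e/20)^d$ almost everywhere.

Since $e/20<1/4$, the area formula contradicts (6). ∎

### 3.5 Proof of Theorem 1

Let $d$ be the largest integer with $(9d^2)^d+1\le n$, so that $d=\Theta(\log n/\log\log n)$. Let $X$ consist of $Y$, a root $r$ with $|r|=5$, and arbitrary further points that bring the total to $n$.

Let $T$ be any tree containing $X$ whose distances on $X$ dominate the Euclidean distances. Regard its edges as intervals. The *height* of a point of $T$ is its tree distance from $r$. Every $x\in Y$ has height $h(x)\ge1$.

For $x\in Y$, put $i(x)=\lfloor4h(x)\rfloor$. Label $x$ by the point at height $(i(x)-1)/4$ on its path to $r$. Let $I_x$ be the open part of that path between heights $(i(x)-1)/4$ and $i(x)/4$.

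Each $x$ is within tree distance $1/2$ of its label. So the labels partition $Y$ into clusters of Euclidean diameter at most 1.

If $I_x$ and $I_y$ share a point, then $i(x)=i(y)$, and the two paths coincide from that point to $r$. Hence $x$ and $y$ have the same label. Points with different labels therefore have disjoint intervals, each of length $1/4$.

Let $S$ consist of $r$ and the points of the walk given by Proposition 6 for this partition. Then $T[S]$ has length more than $Q/4$. The walk, together with one edge to $r$, connects $S$ at cost at most $1+9=10$. So the ratio of $T$ is at least
$$\frac Q{40}=\Omega\Big(\frac{d^{3/2}}{\log d}\Big)
=\Omega\!\left(\frac{\log^{3/2}n}{(\log\log n)^{5/2}}\right).\qquad∎$$

## 4. What remains open

For Euclidean USTs, a factor $(\log\log n)^{5/2}$ separates the two bounds. For general metrics, the optimal exponent of $\log n$ now lies between $3/2$ and $2$, and this paper does not determine it. Theorem 1 concerns trees only. Whether universal tours can always achieve $O(\log n)$ remains open.

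## References

1. N. Alon, Y. Azar. On-line Steiner trees in the Euclidean plane. *Discrete Comput. Geom.*, 1993.
2. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
3. G. Besson, G. Courtois, S. Gallot. Entropies et rigidités des espaces localement symétriques de courbure strictement négative. *Geom. Funct. Anal.*, 1995.
4. A. Bhalgat, D. Chakrabarty, S. Khanna. Optimal lower bounds for universal and differentially private Steiner trees and TSPs. APPROX 2011. arXiv:1011.3770.
5. C. Busch, D. Q. Chen, A. Filtser, D. Hathcock, D. E. Hershkowitz, R. Rajaraman. One tree to rule them all: poly-logarithmic universal Steiner tree. FOCS 2023. arXiv:2308.01199.
6. M. Charikar, C. Chekuri, A. Goel, S. Guha, S. Plotkin. Approximating a finite metric by a small number of tree metrics. FOCS 1998.
7. J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *J. Comput. Syst. Sci.*, 2004.
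8. A. Filtser. Scattering and sparse partitions, and their applications. ICALP 2020. arXiv:2001.04447.
9. I. Gorodezky, R. Kleinberg, D. Shmoys, G. Spencer. Improved lower bounds for the universal and a priori TSP. APPROX 2010.
10. A. Gupta, M. Hajiaghayi, H. Räcke. Oblivious network design. SODA 2006.
11. M. Imase, B. Waxman. Dynamic Steiner tree problem. *SIAM J. Discrete Math.*, 1991.
12. L. Jia, G. Lin, G. Noubir, R. Rajaraman, R. Sundaram. Universal approximations for TSP, Steiner tree, and set cover. STOC 2005.
13. W. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.
14. L. Kamma, R. Krauthgamer, H. L. Nguyễn. Cutting corners cheaply, or how to remove Steiner points. *SIAM J. Comput.*, 2015. arXiv:1304.1449.
15. H. Federer. *Geometric Measure Theory*. Springer, 1969.
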